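\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsthm,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}[theorem]{Result}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Cg}{\mathsf{C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Prim}{\operatorname{Prim}}

\title{A Betti Number Theorem for Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Gromov's Betti Number Theorem bounds the homology of a closed manifold in terms of its dimension, its diameter and a lower bound on sectional curvature. The corresponding statement for Ricci curvature is false. We show that its failure is always inherited from the universal cover, however collapsed the manifold may be. Under a lower Ricci bound and a diameter bound, the total Betti number is at most a constant times that of the universal cover. In particular, Gromov's theorem holds for aspherical manifolds with only a Ricci bound. We also prove a local version, which assumes only that small balls in local covers carry a bounded amount of persistent homology. Finally, we solve a problem of Shen and Wu. Under the same bounds on curvature and diameter, the bounded part of the cohomology of an $n$-manifold has finitely many isometry types in degrees $0$, $1$, $n-1$ and $n$, and can have infinitely many in every degree in between.
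\end{abstract}
\maketitle

\section{Introduction}

One of the basic links between curvature and topology is the following theorem of Gromov. We write $b_k$ for the Betti numbers over a field and $b=\sum_k b_k$.

\begin{theorem}[\cite{Gr81}]\label{thm:gromov}
If $M$ is a closed $n$-manifold with sectional curvature at least $-1$ and diameter at most $D$, then $b(M)\leq C(n,D)$.
\end{theorem}

Let $\MM(n,D)$ be the larger class of closed $n$-manifolds with $\Ric\geq-(n-1)$ and diameter at most $D$. Sha and Yang \cite{SY} showed that Theorem \ref{thm:gromov} fails for this class, so one asks how much of it survives. The first Betti number is bounded. Over $\RR$ this is due to Gromov and Gallot, and over any field it follows from the work of Kapovitch and Wilking \cite{KW}. For aspherical manifolds, Sauer \cite{Sa} bounded the $L^2$-Betti numbers.

All the ordinary Betti numbers are bounded under various additional assumptions. One is uniform local contractibility of $M$ \cite{Pe}, which rules out collapsing \cite{GP}. Two which allow collapsing are a lower bound on the conjugate radius \cite{We} and almost Euclidean local universal covers, in which case the metric can be smoothed \cite{HKRX}.

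With no additional assumption, the best result we know that covers all degrees concerns the \emph{bounded part} $\widetilde H^k(M)$, the image of bounded cohomology in $H^k(M;\RR)$.

\begin{theorem}[Shen and Wu \cite{SW99,SW26}]\label{thm:sw}
For $M\in\MM(n,D)$ we have $\sum_k\dim\widetilde H^k(M)\leq C(n,D)$.
\end{theorem}

The bounded part carries a natural norm. In \cite[Section 3]{SW99}, Shen and Wu posed the problem of whether only finitely many normed spaces $\widetilde H^*(M)$ occur for $M\in\MM(n,D)$, up to isometry.

Theorem \ref{thm:sw} is restricted to real coefficients and does not see amenable topology. For a torus, for instance, the bounded part vanishes in positive degrees. Our first result has neither restriction.

\begin{result}\label{res:global}
Let $M\in\MM(n,D)$ have universal cover $\widetilde M$. Over any field,
\[
b_k(M)\leq C(n)\,e^{(n-1)D}\sum_{j\leq k}b_j(\widetilde M),
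\]
and the map $H_*(M)\to H_*(\pi_1M)$ has rank at most $C(n)e^{(n-1)D}$.
\end{result}

A noncompact universal cover often has infinite Betti numbers, so we also prove a statement whose hypothesis is local. We call a pointed space $(X,x)$ \emph{$(\rho,\beta)$-tame} if $H_*(B(x,\rho(s)))\to H_*(B(x,s))$ has rank at most $\beta(s)$ for all $s\leq1$. Here $\rho$ and $\beta$ are arbitrary positive functions with $\rho(s)\leq s$.

\begin{result}\label{res:local}
Let $M\in\MM(n,D)$. If every unit ball in $M$ has a regular cover which is $(\rho,\beta)$-tame at a lift of its center, then $b(M)\leq C(n,\rho,\beta)\,e^{(n-1)D}$.
\end{result}

In particular, local contractibility need only be assumed for the universal cover, where it no longer prevents $M$ from collapsing. Our last result answers the problem of Shen and Wu in every degree.

\begin{result}\label{res:norm}
If $k\in\{0,1,n-1,n\}$, then for every $D$ the spaces $\widetilde H^k(M)$, $M\in\MM(n,D)$, have finitely many isometry types. If $2\leq k\leq n-2$ and $D$ is large enough, they have infinitely many, even among manifolds with sectional curvature in $[-1,1]$. Thus the answer is yes for $n\leq3$ and no for $n\geq4$.
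\end{result}

The main geometric input is the generalized Margulis lemma of \cite{KW}. Result \ref{res:global} follows from it by a short Mayer--Vietoris argument. Result \ref{res:local} takes more work, because the orbits of the local deck groups can be arbitrarily dense and arbitrarily large. We first bound the persistent homology of an orbit of an abelian group by adapting Hopf's argument for $H$-spaces (Section \ref{sec:rips}). We then use this to pass from a cover to its quotient, one cyclic group at a time (Section \ref{sec:descent}). The two bounds are assembled in Section \ref{sec:main}, and the two halves of Result \ref{res:norm} are proved in Sections \ref{sec:appl} and \ref{sec:lower}.

\section{Preliminaries}

Throughout, $n\geq2$, Riemannian manifolds are connected and balls are open. Homology is taken with coefficients in a field $\kk$, and no constant depends on $\kk$. The value of $C(n)$ may change from line to line. For group homology and the spectral sequences used below we refer to \cite[Chapter VII]{Br}.

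\subsection{Geometric preliminaries}
We use the Bishop--Gromov inequality freely. It shows, for example, that each $M\in\MM(n,D)$ is covered by at most $C(n)e^{(n-1)D}$ unit balls.

\begin{definition}
A group $\Lambda$ has \emph{type $(\ell,I)$} if there is a series $1=\Lambda_0\lhd\Lambda_1\lhd\dots\lhd\Lambda_\ell=\Lambda$ in which every factor is cyclic or has order at most $I$.
\end{definition}

This property passes to subgroups and quotients.

\begin{theorem}[Theorems 1 and 6 of \cite{KW}]\label{thm:kw}
\leavevmode
\begin{enumerate}
\item There are $\eps=\eps(n)\in(0,1)$ and $I=I(n)$ such that, in any complete $n$-manifold with $\Ric\geq-(n-1)$, the image of $\pi_1(B(p,\eps),p)\to\pi_1(B(p,1),p)$ has type $(n+1,I)$.
\item There are $\eps_0=\eps_0(n,D)>0$ and $J=J(n,D)$ with the following property. For $M\in\MM(n,D)$ and $p\in M$, there are $\eps'\geq\eps_0$ and a normal nilpotent subgroup of $\pi_1(M,p)$ which is contained, with index at most $J$, in the image of $\pi_1(B(p,\eps'),p)$.
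\end{enumerate}
\end{theorem}

In \cite{KW}, the conclusion of (1) is that there is a subgroup of bounded index with a nilpotent basis of length at most $n$. Such a basis gives a series of length $n$ with cyclic factors, and passing to the normal core gives our statement. The curvature bound is strict there, which can be arranged by rescaling.

\begin{lemma}\label{lem:group}
If $\Lambda$ has type $(\ell,I)$ and $W$ is a $\kk\Lambda$-module, then $\dim H_a(\Lambda;W)\leq(a+1)^\ell I^a\dim W$.
\end{lemma}

\begin{proof}
A cyclic group has a free resolution of rank at most one in each degree. For a group of order at most $I$, the bar resolution has rank at most $I^a$ in degree $a$. Now use induction on $\ell$ and the Hochschild--Serre spectral sequence.
\end{proof}

\subsection{Modules and ranks}
A \emph{persistence module} $V$ is a functor to vector spaces from an interval $(0,t_0]$, or from a product of two such intervals with the product order. For $t\leq t'$, we write $\rk V(t,t')$ for the rank of $V(t)\to V(t')$. To keep track of uniformity we work with families of modules. Different members of a family may be defined over different fields.

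\begin{definition}
A family $(V_\omega)$ of persistence modules is \emph{small} if for every $t'$ there are $t\leq t'$ and $c<\infty$ such that $\rk V_\omega(t,t')\leq c$ for all $\omega$.
\end{definition}

We usually omit $\omega$. Decreasing $t$ or increasing $t'$ cannot increase the rank, so it is enough to check the condition for $t'$ near $0$. Finite sums, tensor products and subquotients of small families are small.

\begin{lemma}\label{lem:ext}
If $V'\to V\to V''$ is exact and $t_0\leq t_1\leq t_2$, then
\[
\rk V(t_0,t_2)\leq\rk V''(t_0,t_1)+\rk V'(t_1,t_2).
\]
In particular, if $V'$ and $V''$ are small, so is $V$.
\end{lemma}

\begin{proof}
The kernel of $V(t_0)\to V''(t_1)$ has codimension at most $\rk V''(t_0,t_1)$. Its image in $V(t_1)$ comes from $V'(t_1)$, so its image in $V(t_2)$ has dimension at most $\rk V'(t_1,t_2)$.
\end{proof}

\subsection{Spectral Sequences}
The next lemma is the rank estimate behind Gromov's covering argument \cite{Gr81}. Govc and Skraba \cite{GS} propagate smallness through a spectral sequence of persistence modules in the same way, with a notion of smallness defined by interleavings.

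\begin{lemma}\label{lem:ss}
Suppose a first quadrant spectral sequence of persistence modules converges to $H_*$. For any page $r$ and any $t_0\leq\dots\leq t_{k+1}$,
\[
\rk H_k(t_0,t_{k+1})\leq\sum_{j=0}^k\rk E^r_{k-j,j}(t_j,t_{j+1}).
\]
In particular, if $E^r_{a,b}$ is small whenever $a+b=k$, then $H_k$ is small.
\end{lemma}

\begin{proof}
The module $H_k$ has a filtration with quotients $E^\infty_{0,k},\dots,E^\infty_{k,0}$, and $E^\infty$ is a subquotient of $E^r$. Apply Lemma \ref{lem:ext} repeatedly, starting from the top of the filtration.
\end{proof}

We need two spectral sequences. The first is the Cartan--Leray sequence $H_a(G;H_b(X))\Rightarrow H_{a+b}(X/G)$ of a covering action.

For the second, let $P$ be a simplicial complex. Write $P_a$ for the set of ordered $(a+1)$-tuples of vertices, with repetitions allowed, which span a simplex. These tuples form a simplicial set with the same homotopy type, which we also denote by $P$. A \emph{diagram} $Y$ over $P$ assigns a space $Y_\sigma$ to each simplex, with compatible maps $Y_\sigma\to Y_\tau$ for the faces $\tau$ of $\sigma$. Let $\Cg(P,Y)$ be the total complex of the double complex $\bigoplus_{\sigma\in P_a}S_b(Y_\sigma)$ of singular chains. Its Mayer--Vietoris spectral sequence has
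\[
E^1_{a,b}=\bigoplus_{\sigma\in P_a}H_b(Y_\sigma),\qquad E^2_{a,b}=H_a(P;H_b(Y)).
\]
Suppose the $Y_\sigma$ are the intersections of open sets $Y_v$ indexed by the vertices of $P$, and $P$ contains their nerve. Then the augmentation $\Cg(P,Y)\to S_*(\bigcup_vY_v)$ is an isomorphism on homology.

\section{Tame Covers}\label{sec:tame}

In this section we make the local hypothesis precise and extract what we need from the Margulis lemma. Let $M$ be a complete $n$-manifold with $\Ric\geq-(n-1)$. Fix functions $\rho,\beta:(0,1]\to(0,\infty)$ with $\rho(s)\leq s$.

\begin{definition}
A \emph{local cover} at $p\in M$ is a connected regular covering $X\to B(p,1)$, with the lifted Riemannian metric and a point $x$ over $p$. It is \emph{$(\rho,\beta)$-tame} if $H_*(B(x,\rho(s)))\to H_*(B(x,s))$ has rank at most $\beta(s)$ for all $s\in(0,1]$.
\end{definition}

For example, $X$ may be the universal cover of $B(p,1)$, or a component of the preimage of $B(p,1)$ in $\widetilde M$. In the second case, the balls $B(x,s)$ are just balls in $\widetilde M$. If each $B(x,\rho(s))$ is contractible inside $B(x,s)$, we may take $\beta=1$. In general, $\beta(s)$ is allowed to tend to infinity as $s\to0$.

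\begin{definition}
A group with a left-invariant metric is \emph{$\kappa$-doubling} if, for all $\delta\leq1/20$, every $\delta$-separated subset of a ball of radius $3\delta$ has at most $\kappa$ elements.
\end{definition}

A group acting freely by isometries on a pointed space $(X,x)$ is always given the metric $d(gx,g'x)$.

\begin{lemma}\label{lem:tower}
For each local cover $(X,x)$ at $p$, there are pointed Riemannian coverings $X=X_0\to X_1\to\dots\to X_{n+1}$ with the following properties.
\begin{enumerate}
\item $X_j=X_{j-1}/G_j$, where $G_j$ is $\kappa(n)$-doubling and is either cyclic or of order at most $I(n)$.
\item For $s\leq\eps(n)$, the ball of radius $s$ about the base point of $X_{n+1}$ projects homeomorphically onto $B(p,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the image of $\pi_1(B(p,\eps),p)$ in the deck group. By Theorem \ref{thm:kw}, it has a series $(\Lambda_j)$ of type $(n+1,I)$. Put $X_j=X/\Lambda_j$ and $G_j=\Lambda_j/\Lambda_{j-1}$. Each $X_j$ covers $B(p,1)$, so closed balls of radius less than $1$ about its base point are compact. The doubling property then follows from Bishop--Gromov.

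The group $\Lambda$ is the stabilizer of the component $\Omega$ of the preimage of $B(p,\eps)$ which contains $x$. Hence $\Omega/\Lambda\to B(p,\eps)$ is a homeomorphism. Since minimizing geodesics from $p$ lift, this gives (2).
\end{proof}

\section{Rips Complexes of Abelian Groups}\label{sec:rips}

Let $G$ be a group with a left-invariant metric, and let $G_\delta$ be the subgroup generated by the ball of radius $\delta$ about the identity. The \emph{Rips complex} $P(\delta)$ has vertex set $G_\delta$, and its simplices are the finite sets of diameter less than $\delta$. It is connected.

In this section, $G$ ranges over all $\kappa$-doubling abelian groups, for a fixed integer $\kappa$. Addition of tuples then defines maps of simplicial sets
\begin{equation}\label{eq:add}
P(\delta)\times P(\delta')\to P(\delta+\delta'),
\end{equation}
which restrict to the inclusions on $P(\delta)\times\{0\}$ and $\{0\}\times P(\delta')$. Thus $P$ behaves like an $H$-space. We first check that it also behaves like a finite dimensional one.

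\begin{lemma}\label{lem:vanish}
If $\delta\leq1/20$ and $k\geq\kappa$, the map $H_k(P(\delta))\to H_k(P(3\delta))$ is zero.
\end{lemma}

\begin{proof}
Choose a maximal $\delta$-separated subset $S\subseteq G_\delta$ and a map $s:G_\delta\to S$ which moves each point by less than $\delta$. Then $s$ is a simplicial map $P(\delta)\to P(3\delta)$ contiguous to the inclusion. It lands in the subcomplex spanned by $S$, whose simplices have at most $\kappa$ vertices.
\end{proof}

The following is a persistent version of Hopf's argument \cite{Ho} that a finite dimensional $H$-space has few primitive classes.

\begin{proposition}\label{prop:hopf}
For each $k$, the family $\delta\mapsto H_k(P(\delta))$ is small.
\end{proposition}

\begin{proof}
The case $k=0$ is clear, and we proceed by induction. The reduced coproduct gives an exact sequence
\[
0\to\Prim_k\to H_k(P)\to\bigoplus_{0<j<k}H_j(P)\otimes H_{k-j}(P),
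\]
whose last term is small. By Lemma \ref{lem:ext}, it suffices to show that $\Prim_k$ is small. Fix $\delta'\leq1/20$ and put $\delta=\delta'/(3\kappa)$. We claim that $\rk\Prim_k(\delta,\delta')<\kappa$.

If not, there are $x_1,\dots,x_\kappa\in\Prim_k(\delta)$ with independent images in $H_k(P(\delta'))$. Choose $\xi_1,\dots,\xi_\kappa\in H^k(P(\delta'))$ dual to these images, and let $m:P(\delta)^\kappa\to P(\delta')$ be the sum map.

The class of a point and $x_i$ span a subcoalgebra $A_i$ of $H_*(P(\delta))$. Hence $A=A_1\otimes\dots\otimes A_\kappa$ is a subcoalgebra of $H_*(P(\delta)^\kappa)$, and restriction is a homomorphism of graded algebras
\[
H^*(P(\delta)^\kappa)\to A^*=\bigotimes_{i=1}^\kappa\kk[t_i]/(t_i^2),\qquad\deg t_i=k.
\]
As $m$ is the inclusion on each factor, $m^*\xi_i$ restricts to $t_i$. So $m^*(\xi_1\cdots\xi_\kappa)$ restricts to $t_1\cdots t_\kappa\neq0$, and $m$ is nonzero on homology in degree $k\kappa\geq\kappa$. But $m$ factors through $P(\delta'/3)\to P(\delta')$, contradicting Lemma \ref{lem:vanish}.
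\end{proof}

A deck transformation with small displacement can act nontrivially on the homology of a small ball. For this reason we also need local coefficients.

\begin{proposition}\label{prop:twisted}
Given $k$, $w$ and $\eta>0$, there are $\delta\in(0,\eta]$ and $c$ with the following property. For every $G$ and every local system $W$ of rank at most $w$ on $P(\eta)$, the map $H_k(P(\delta);W)\to H_k(P(\eta);W)$ has rank at most $c$.
\end{proposition}

\begin{proof}
By extension of scalars, we may assume $\kk$ is algebraically closed. It suffices to show that the family $\delta\mapsto H_k(P(\delta);W)$, $\delta\leq\eta/2$, indexed by the pairs $(G,W)$, is small.

By \eqref{eq:add}, the image of $\pi_1P(\eta/2)$ in $\pi_1P(\eta)$ is abelian. Commuting matrices can be triangularized simultaneously, so over $P(\eta/2)$ the system $W$ has a filtration with at most $w$ quotients of rank one. By Lemma \ref{lem:ext}, it is enough to treat the family of all systems $L$ of rank one on $P(\eta/2)$.

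Fix $\delta'\leq\eta/2$. If $L$ is trivial on $P(\delta'/2)$, Proposition \ref{prop:hopf} supplies a uniform $\delta\leq\delta'/2$ and a uniform bound on the rank. Otherwise, there is a loop $\ell$ in $P(\delta'/2)$, based at $0$, with monodromy $\lambda\neq1$. The formula $(y,t)\mapsto y+\ell(t)$ defines a homotopy from the inclusion $\iota:P(\delta'/2)\to P(\delta')$ to itself. Transport along this homotopy is an automorphism of $\iota^*L$. It equals $\lambda$ at $0$, and hence everywhere. So $\iota_*=\lambda\iota_*$ on homology with coefficients in $L$, and $\iota_*=0$.
\end{proof}

The proposition also holds for the groups of order at most $I$, abelian or not, because then $P(\eta)_k$ has at most $I^{k+1}$ elements.

\section{From Covers to Quotients}\label{sec:descent}

We now treat one step of the tower in Lemma \ref{lem:tower}. Consider a family of triples $(X,x,G)$, where $G$ acts freely and properly discontinuously by isometries on the Riemannian manifold $X$. We assume the following, with $\kappa$ and $I$ fixed:
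\begin{itemize}
\item each $G$ is $\kappa$-doubling, and is cyclic or of order at most $I$;
\item for each $b$, the family $r\mapsto H_b(B(x,r))$ is small.
\end{itemize}
We first consider the tube $T(\delta)=G_\delta\cdot B(x,\delta/2)$ around the orbit, whose diameter is not controlled.

\begin{proposition}\label{prop:tube}
For each $k$, the family $\delta\mapsto H_k(T(\delta))$ is small.
\end{proposition}

\begin{proof}
The idea is to vary the scale of the nerve and the radius of the balls separately. For a simplex $\sigma$ of $P(\delta)$, put $B_\sigma(r)=\bigcap_{g\in\sigma}B(gx,r)$. Let $\Cg(\delta,r)$ be the total complex of this diagram. The nerve of the balls $B(gx,\delta/2)$, $g\in G_\delta$, lies in $P(\delta)$, so
\[
H_k(T(\delta))\cong H_k(\Cg(\delta,\delta/2)),
\]
naturally in $\delta$. Every pair $(\delta,r)$ lies above a pair of the form $(\delta'',\delta''/2)$. It therefore suffices to show that the two-parameter family $H_k(\Cg(\delta,r))$ is small. By Lemma \ref{lem:ss}, it is enough to do this for each $E^2_{a,b}(\delta,r)$.

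Fix $(\delta',r')$. By assumption, there are $s\leq r'/4$ and an integer $w$ such that $H_b(B(x,2s))\to H_b(B(x,r'/2))$ has rank at most $w$ for all triples. Put $\eta=\min\{\delta',s/(w+1)\}$. For a given triple and $0\leq j\leq w+1$, let $\psi(j)$ be the rank of
\[
H_b(B(x,2s-j\eta))\to H_b(B(x,r'/2+j\eta)).
\]
The function $\psi$ is nonincreasing with values in $\{0,\dots,w\}$, so $\psi(j)=\psi(j+1)$ for some $j\leq w$. Put $u=2s-j\eta$ and $v=r'/2+(j+1)\eta$. Then $s\leq u\leq v\leq r'$.

Let $\sigma$ be a simplex of $P(\eta)$, let $\tau\subseteq\sigma$ be a face and let $g\in\tau$. The triangle inequality gives
\[
B(gx,u-\eta)\subseteq B_\sigma(u)\subseteq B(gx,u)\subseteq B(gx,v-\eta)\subseteq B_\tau(v)\subseteq B(gx,v).
\]
Hence the rank of $H_b(B_\sigma(u))\to H_b(B_\tau(v))$ lies between $\psi(j+1)$ and $\psi(j)$, and so equals $\psi(j)$. It follows that the spaces
\[
W_\sigma=\operatorname{im}\bigl(H_b(B_\sigma(u))\to H_b(B_\sigma(v))\bigr)
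\]
all have dimension $\psi(j)$, and that the maps $W_\sigma\to W_\tau$ are isomorphisms. In other words, $W$ is a local system of rank at most $w$ on $P(\eta)$.

For $\delta\leq\eta$, the map $E^2_{a,b}(\delta,s)\to E^2_{a,b}(\delta',r')$ factors through $H_a(P(\delta);W)\to H_a(P(\eta);W)$. Although $j$ and $W$ depend on the triple, $s$, $w$ and $\eta$ do not. Proposition \ref{prop:twisted} and the remark after it now give a uniform $\delta$ and a uniform bound on the rank.
\end{proof}

\begin{theorem}\label{thm:descent}
Let $\bar x$ be the image of $x$ in $X/G$. For each $k$, the family $r\mapsto H_k(B(\bar x,r))$ is small.
\end{theorem}

\begin{proof}
If $gT(\delta)$ meets $T(\delta)$, then $g\in G_\delta$. Hence $B(\bar x,\delta/2)=T(\delta)/G_\delta$, and the Cartan--Leray spectral sequence, which is natural in $\delta$, has
\[
E^2_{a,b}(\delta)=H_a(G_\delta;H_b(T(\delta))).
\]
The map $E^2_{a,b}(\delta)\to E^2_{a,b}(\delta')$ factors through $H_a(G_\delta;W)$, where $W$ is the image of $H_b(T(\delta))$ in $H_b(T(\delta'))$. Given $\delta'$, Proposition \ref{prop:tube} lets us choose $\delta$ so that $\dim W$ is uniformly bounded. Since $G_\delta$ has type $(1,I)$, Lemma \ref{lem:group} shows that $E^2_{a,b}$ is small. Now apply Lemma \ref{lem:ss}.
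\end{proof}

\section{Main Theorems}\label{sec:main}

We begin with the global bound, which is the simpler of the two and does not use Sections \ref{sec:tame}--\ref{sec:descent}. Its proof replaces each piece of a cover by a space determined by the local fundamental group. This device is familiar from the theory of amenable covers, see \cite{LS}.

\begin{theorem}\label{thm:global}
Let $M$ be a complete $n$-manifold with $\Ric\geq-(n-1)$, and let $A\subseteq M$ be covered by $\nu$ unit balls. Let $f:M\to Z$ be a map to a connected CW complex with universal cover $\widetilde Z$. Then $f_*:H_k(A)\to H_k(Z)$ has rank at most
\[
C(n)\,\nu\sum_{j\leq k}b_j(\widetilde Z).
\]
\end{theorem}

\begin{proof}
The map factors through $H_k(M)$, so we may assume $k\leq n$. Let $r=\eps(n)/3$, choose a maximal $r$-separated subset $\{p_i\}$ of $A$, and let $P$ be the nerve of the balls $B(p_i,r)$. By Bishop--Gromov, $|P_a|\leq C(n)\nu$ for $a\leq n$.

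The intersections $U_\sigma=\bigcap_{i\in\sigma}B(p_i,r)$ may have many components. However, for $i\in\sigma$ we have
\[
U_\sigma\subseteq B(p_i,r)\subseteq\bigcap_{j\in\sigma}B(p_j,3r).
\]
Since balls are connected, $U_\sigma$ lies in a single component $V_\sigma$ of the right hand side. If $\tau$ is a face of $\sigma$, then $V_\sigma\subseteq V_\tau$.

Let $\Pi=\pi_1Z$ and let $X=f^*\widetilde Z\subseteq M\times\widetilde Z$ be the induced $\Pi$-covering of $M$. Define
\[
Z_\sigma=\bigl(\pi_0(X|_{V_\sigma})\times\widetilde Z\bigr)/\Pi.
\]
These spaces form a diagram over $P$ with compatible maps to $Z$. Sending a point $(y,z)\in X|_{V_\sigma}$ to the pair consisting of its component and $z$ induces maps $U_\sigma\to Z_\sigma$. They commute with the face maps, and their composites to $Z$ are restrictions of $f$. Therefore $f_*:H_k(A)\to H_k(Z)$ factors through $H_k(\Cg(P,Z_\bullet))$.

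As $V_\sigma$ is connected, $Z_\sigma\cong\widetilde Z/\Lambda_\sigma$ with $\Lambda_\sigma=f_*\pi_1(V_\sigma)$. Since $V_\sigma$ lies in a ball of radius $\eps(n)$, this group has type $(n+1,I)$. By Lemma \ref{lem:group} and the Cartan--Leray spectral sequence, $b_q(Z_\sigma)\leq C(n)\sum_{j\leq q}b_j(\widetilde Z)$ for $q\leq n$. Finally,
\[
\dim H_k(\Cg(P,Z_\bullet))\leq\sum_{a\leq k}\ \sum_{\sigma\in P_a}b_{k-a}(Z_\sigma),
\]
which gives the claim.
\end{proof}

Result \ref{res:global} is the case $A=M$, with $f$ either the identity or the classifying map. We now prove Result \ref{res:local}.

\begin{theorem}\label{thm:local}
If $M\in\MM(n,D)$ has a $(\rho,\beta)$-tame local cover at every point, then $b(M)\leq C(n,\rho,\beta)e^{(n-1)D}$.
\end{theorem}

\begin{proof}
Consider the family of all $(\rho,\beta)$-tame local covers $(X,x)$, at all points $p$ of all complete $n$-manifolds with $\Ric\geq-(n-1)$. By definition, $r\mapsto H_*(B(x,r))$ is small. Apply Theorem \ref{thm:descent} to each of the $n+1$ steps of Lemma \ref{lem:tower}. We find that $r\mapsto H_*(B(p,r))$ is small.

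Hence there are a constant $c$ and radii $r_0<\dots<r_{n+1}\leq\eps(n)$, depending only on $n$, $\rho$ and $\beta$, such that $r_j\leq r_{j+1}/4$ and
\[
H_*(B(p,r_j))\to H_*(B(p,r_{j+1}/2))
\]
has rank at most $c$ for all $p\in M$ and $j\leq n$.

The rest is Gromov's covering argument. Choose a maximal $r_0$-separated set $\{p_i\}$ in $M$, and let $P$ be the nerve of the balls $B(p_i,r_0)$. Let $\Cg(r)$ be the total complex of the diagram $B_\sigma(r)=\bigcap_{i\in\sigma}B(p_i,r)$ over this fixed $P$. For $i\in\sigma$,
\[
B_\sigma(r_j)\subseteq B(p_i,r_j)\subseteq B(p_i,r_{j+1}/2)\subseteq B_\sigma(r_{j+1}),
\]
so $\rk E^1_{a,b}(r_j,r_{j+1})\leq c|P_a|$. The isomorphism $H_k(\Cg(r_0))\to H_k(M)$ factors through $H_k(\Cg(r_{k+1}))$. Lemma \ref{lem:ss} gives $b_k(M)\leq c\sum_{a\leq k}|P_a|$, and by Bishop--Gromov $|P_a|\leq C(n,r_0)e^{(n-1)D}$ for $a\leq n$.
\end{proof}

\section{Applications}\label{sec:appl}

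We record three special cases of the main theorems, and then turn to the problem of Shen and Wu.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item If $M\in\MM(n,D)$ is aspherical, then $b(M)\leq C(n)e^{(n-1)D}$.
\item If $M\in\MM(n,D)$ and every ball $B(x,\rho(s))\subseteq\widetilde M$, $s\leq1$, is contractible inside $B(x,s)$, then $b(M)\leq C(n,\rho)e^{(n-1)D}$.
\item If $M$ is a complete $n$-manifold with $\Ric\geq0$, compact or not, then $b_k(M)\leq C(n)\sum_{j\leq k}b_j(\widetilde M)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Only (3) needs an argument. Any finite set of homology classes is carried by a compact set $A$. After rescaling, $A$ lies in one unit ball, and Theorem \ref{thm:global} applies.
\end{proof}

Bounded classes are pulled back from the classifying space of $\pi_1M$ \cite{Gr82}, so Result \ref{res:global} also implies Theorem \ref{thm:sw}.

From now on, coefficients are real. Let $\|\cdot\|_1$ be the $\ell^1$-seminorm on homology, and let $\overline H_k(M)$ be the quotient of $H_k(M)$ by the classes of seminorm zero. The norm of a class in $\widetilde H^k(M)$ is the infimum of the supremum norms of the cocycles representing it. By the Hahn--Banach theorem, $\widetilde H^k(M)$ is the dual normed space of $\overline H_k(M)$, so we may work with the latter. We use two theorems of Gromov \cite{Gr82}.
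\begin{itemize}
\item \emph{Mapping theorem.} A map of connected countable CW complexes which is onto on $\pi_1$ with amenable kernel preserves $\|\cdot\|_1$.
\item \emph{Additivity.} In dimension at least $3$, the simplicial volume $\|M\|=\|[M]\|_1$ is additive under connected sums.
\end{itemize}

We first show that the seminorm is pulled back from one of finitely many models. Let $q:M^+\to M$ be the orientation cover, or the identity if $M$ is orientable. The map $q_*$ is onto, and $M^+$ has diameter at most $4D$.

\begin{lemma}\label{lem:model}
Given $n$ and $D$, there are $L,\eta>0$ and finitely many pairs $(U,|\cdot|)$, where $U$ is a compact smooth domain in a Euclidean space and $|\cdot|$ is a seminorm on $H_*(U)$, with the following property. For each $M\in\MM(n,D)$, there is a smooth $L$-Lipschitz map $\Phi$ from $M^+$ to one of the domains $U$, with image at distance more than $\eta$ from $\partial U$, such that
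\[
\|q_*z\|_1=|\Phi_*z|\qquad\text{for all }z\in H_*(M^+).
\]
If we restrict to $\vol M\geq v>0$ and let the data depend on $v$, we can also arrange that $\Phi^*$ is onto in degree one.
\end{lemma}

\begin{proof}
Let $\pi=\pi_1(M,p)$ and $\pi^+=\pi_1M^+$. For the first statement, let $N$ be the intersection of $\pi^+$ with the subgroup in Theorem \ref{thm:kw}(2). For the second, let $N=1$. The group $Q=\pi/N$ acts on $X=\widetilde M/N$. Fix $x\in X$ over $p$ and put
\[
S=\{g\in Q\mid d(gx,x)<2D+2\}.
\]

We claim that $|S|$ is bounded. In the first case, let $\Gamma$ be the image of $\pi_1(B(p,\eps'),p)$ in $\pi$. If $d(gx,g'x)<2\eps_0$, then $g^{-1}g'\in\Gamma/N$. So a ball of radius $\eps_0$ contains at most $2J$ orbit points, and Bishop--Gromov bounds $|S|$. In the second case, as in \cite{An}, the translates of a fundamental domain by $S$ are disjoint, have volume at least $v$, and lie in a ball of radius $3D+2$.

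Next, only finitely many pairs $(Q,S)$ occur. The group $\pi$ is generated by the classes of loops of length less than $2D+2$, with defining relations of length three (\cite{Ma}, applied to a ball of radius $D+1$ in $\widetilde M$). In the first case, $\Gamma$ is generated by some of these classes, as one sees by cutting a loop into short arcs and joining their ends to $p$ by minimizing geodesics. Its subgroup $N$ has index at most $2J$, and so is generated by words of length at most $4J$. In both cases, $Q$ therefore has a presentation on $S$ with relations of bounded length. There are also only finitely many possibilities for the subgroup $Q^+=\pi^+/N$.

Let $R$ be the simplicial complex with vertex set $Q$ in which a set spans a simplex if $g^{-1}g'\in S$ for all its elements $g,g'$. The group $Q^+$ acts on $R$ with finite stabilizers, and $K=R/Q^+$ is a finite polyhedron. Since coefficients are real, we have maps
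\[
H_*(K)\cong H_*^{Q^+}(R)\to H_*(Q^+)\to H_*(Q).
\]
Give $H_*(K)$ the pullback of the $\ell^1$-seminorm. Embed $K$ piecewise linearly in a Euclidean space, choose a compact smooth neighborhood $U$ which retracts onto it, and pull the seminorm back to $H_*(U)$. These choices depend only on $(Q,S,Q^+)$.

The functions $\varphi_g(y)=\max\{0,D+1-d(y,gx)\}$ are $1$-Lipschitz. Their sum is at least $1$, and at most $|S|$ of them are nonzero at any point. After normalization, they are the barycentric coordinates of an equivariant map $X\to R$. This descends to a map $M^+\to K$ with bounded Lipschitz constant, and we let $\Phi$ be a close smooth approximation of it in $U$.

The composite $H_*(M^+)\to H_*(K)\to H_*(Q)$ is induced by $M^+\to M\to BQ$. As $N$ is amenable, the formula for the seminorm follows from the mapping theorem. If $N=1$, the isomorphism $H_1(M^+)\to H_1(Q^+)$ factors through $\Phi_*$, so $\Phi^*$ is onto in degree one.
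\end{proof}

Thus $\overline H_k(M)$ is determined by the model and the subspace $\Phi_*H_k(M^+)\subseteq H_k(U)$. What remains is to understand how many positions this subspace can take.

\begin{theorem}\label{thm:finite}
For $k\in\{0,1,n-1,n\}$, the spaces $\overline H_k(M)$, $M\in\MM(n,D)$, have finitely many isometry types.
\end{theorem}

\begin{proof}
There are only two normed spaces of dimension at most one, and $\overline H_1(M)=0$. So we may assume $k=n-1\geq2$ and $\dim\overline H_{n-1}(M)\geq2$. Write $v=\vol M^+$. We first show that $v\geq v_0(n,D)>0$.

Let $\Phi:M^+\to U\subseteq\RR^m$ be given by the first part of Lemma \ref{lem:model}. By Thom's theorem \cite{Th}, some nonzero multiple of each integral class in $H^{n-1}(U)$ is dual to a compact cooriented submanifold of codimension $n-1$ with boundary in $\partial U$. For each model, fix such submanifolds $Y_i$ whose dual classes $a_i$ form a basis. The maps
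\[
\Psi_i:M^+\times Y_i\to\RR^m,\qquad\Psi_i(y,z)=z-\Phi(y),
\]
have bounded Lipschitz constants, and their domains have dimension $m+1$. By the coarea formula and Sard's theorem, $\Psi_i$ has a regular value $w$ of norm less than $\eta$ whose preimage has length at most $Cv$, where $C=C(n,D)$. The projection of this preimage to $M^+$ is the closed $1$-manifold $(\Phi+w)^{-1}(Y_i)$, which is Poincar\'e dual to $\Phi^*a_i$.

By assumption, two of the classes $\Phi^*a_i$ are independent. So there are two closed curves of length at most $Cv$ which are independent in $H_1(M^+)$. Join them to a base point by shortest paths to obtain $\gamma_1,\gamma_2\in\pi_1M^+$. The elements $\gamma_1^a\gamma_2^b$ with $0\leq a,b\leq1/v$ are distinct and are represented by loops of length at most $16D+2C$. The corresponding translates of a fundamental domain have total volume at least $v^{-2}v$, and they lie in a ball of radius $20D+2C$ in $\widetilde M$. Bishop's inequality now gives $v\geq v_0$.

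We may therefore use the second part of Lemma \ref{lem:model}, with a new map $\Phi$. Poincar\'e duality and the surjectivity of $\Phi^*$ in degree one give
\[
\Phi_*H_{n-1}(M^+)=H^1(U)\cap\Phi_*[M^+].
\]
The class $\Phi_*[M^+]$ is integral. Its pairing with any fixed closed $n$-form on $U$ is bounded, because $L$ and $\vol M^+$ are. Hence it takes only finitely many values, and so does the subspace above.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We give two examples. The first concerns the form of our estimates, and the second completes the proof of Result \ref{res:norm}.

\subsection{First Example}
Let $\Sigma_g$ be a genus $g$ cover of a fixed closed hyperbolic surface. The aspherical manifold $\Sigma_g\times T^{n-2}$ is covered by $O(g)$ unit balls and has $b_1\geq2g$. So the linear dependence on $\nu$ in Theorem \ref{thm:global} is optimal. There are also hyperbolic surfaces of genus $g$ and diameter $(1+o(1))\log g$ \cite{BCP}. Hence exponential dependence on $D$ is necessary in Results \ref{res:global} and \ref{res:local}, and for $n=2$ the exponent is optimal.

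\subsection{Second Example}
Fix $2\leq k\leq n-2$. We construct a $(k+1)$-manifold $B$ for which $\overline H_k(B)$ is $\RR^3$ with the $\ell^1$-norm, and then use circle bundles to cut out planes in it.

Let $F$ be a closed oriented $k$-manifold with $\|F\|>0$ and a self-map of degree $-1$. For example, take the connected sum of a hyperbolic manifold and its mirror image. Let $F^\circ$ be $F$ with an open disk removed.

Let $S$ be the connected sum of three copies of $S^1\times S^2$. In the $i$-th summand, let $\gamma_i=S^1\times\{*\}$ and $\Sigma_i=\{*\}\times S^2$. Put $T=T^{k-2}$. In $S\times T$, choose disjoint tubes $S^1\times D^k$ around the three circles $\gamma_i\times\{*\}$, so that $\Sigma_i\times T$ meets the $i$-th tube in $\{*\}\times D^k$ and misses the others. Let $B^\circ$ be the complement of the open tubes, and form $B$ by gluing a copy of $S^1\times F^\circ$ in place of each tube.

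Collapsing $F^\circ$ to $D^k$ gives a map $h:B\to S\times T$ of degree one. Let $u_i\in H^2(S;\ZZ)$ be dual to $\gamma_i$, let $\tau$ be the top cohomology class of $T$, and define
\[
a=(a_1,a_2,a_3):H_k(B)\to\RR^3,\qquad a_i(z)=\langle u_i\times\tau,h_*z\rangle.
\]

\begin{proposition}\label{prop:l1}
For all $z\in H_k(B)$ we have $\|z\|_1=\|F\|\sum_i|a_i(z)|$.
\end{proposition}

\begin{proof}
The group $H_k(B,B^\circ)$ is a sum of three copies of $H_k(F^\circ,\partial F^\circ)\oplus H_{k-1}(F^\circ,\partial F^\circ)$, and $H_{k-1}(F^\circ)$ surjects onto the second summand. Hence $H_k(B)$ is spanned by classes of three kinds.
\begin{itemize}
\item The classes $z_i$ of the hypersurfaces obtained from $\Sigma_i\times T$ by replacing the disk with $F^\circ$. Each hypersurface is a copy of $F\#(S^2\times T)$. So $\|z_i\|_1\leq\|F\|$, by additivity if $k\geq3$ and trivially if $k=2$. With suitable orientations, $a(z_i)$ is the $i$-th basis vector.
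\item The classes $[S^1]\times y$ with $y\in H_{k-1}(F^\circ)$. These have seminorm zero, since the circle has a self-map of degree two.
\item The classes coming from $B^\circ$. The group $\pi_1B^\circ$ is the product of a free group and $\ZZ^{k-2}$. For $k\geq3$ this holds by general position, and for $k=2$ because $B^\circ$ is a connected sum of solid tori. This group has a classifying space of dimension $k-1$, so these classes have seminorm zero by the mapping theorem.
\end{itemize}
The map $a$ vanishes on the second kind because $h_*$ does. It vanishes on the third because $u_i\times\tau$ is dual to $\gamma_i\times\{*\}$. This gives the upper bound.

For the lower bound, collapse $B^\circ$ to a point and project away the circle factors. This defines a map $g:B\to F\vee F\vee F$. Checking on the classes above, we see that $g_*z=\sum_ia_i(z)[F_i]$, where $F_i$ is the $i$-th copy of $F$. Now map each $F_i$ to $F$ with degree $\pm1$, according to the sign of $a_i(z)$. The image of $z$ is $\sum_i|a_i(z)|\,[F]$, and maps do not increase the seminorm.
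\end{proof}

For $j\geq1$, let $u=u_1+u_2-ju_3$, and let $E_j\to B$ be the principal circle bundle with Euler class $e=h^*(u\times1)$. Put $M_j=E_j\times T^{n-k-2}$.

\begin{proposition}\label{prop:plane}
The space $\overline H_k(M_j)$ is isometric to $\RR^2$ with the norm $|s|+|t|+|s+t|/j$.
\end{proposition}

\begin{proof}
The projection $M_j\to B$ is onto on $\pi_1$ with amenable kernel, so it preserves the seminorm. By the Gysin sequence, its image in $H_k(B)$ consists of the classes $z$ with $e\cap z=0$. By Proposition \ref{prop:l1}, it suffices to show that $a$ maps this subspace onto the plane $a_1+a_2=ja_3$.

If $e\cap z=0$, pairing with $h^*(1\times\tau)$ gives $a_1(z)+a_2(z)-ja_3(z)=0$. Conversely, let $(c_1,c_2,c_3)$ lie in the plane, and let $\theta\in H^1(S)$ be dual to $\sum_ic_i[\Sigma_i]$. Then $u\cup\theta=0$, so the class $z$ dual to $h^*(\theta\times1)$ satisfies $e\cap z=0$. Since $h$ has degree one, $h_*z=\pm\sum_ic_i[\Sigma_i\times T]$, and hence $a(z)=\pm(c_1,c_2,c_3)$.
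\end{proof}

\begin{corollary}
The spaces $\widetilde H^k(M_j)$ have infinitely many isometry types, and the manifolds $M_j$ carry metrics with sectional curvature in $[-1,1]$ and uniformly bounded diameter.
\end{corollary}

\begin{proof}
The unit balls in Proposition \ref{prop:plane} are hexagons which converge to a parallelogram as $j\to\infty$. Their Banach--Mazur distances to the parallelogram are greater than $1$ and tend to $1$, so they take infinitely many values. The first claim follows by duality.

For the second, fix a metric on $B$ with sectional curvature in $[-1/2,1/2]$, and choose a connection on $E_j$. As the length of the fibers tends to zero, the curvature tensor of the connection metric tends uniformly to that of the product $B\times S^1$. For each $j$, choose the fibers short enough, and take the product with a fixed flat torus.
\end{proof}

Together with Theorem \ref{thm:finite}, this proves Result \ref{res:norm}.

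\section{Discussion}

Our results show that under a lower Ricci bound, dividing by the fundamental group cannot create an unbounded amount of homology, either globally or locally. Some hypothesis on the covers is needed by \cite{SY}. A lower bound on their volume is not enough, since Perelman \cite{Pr} constructed simply connected noncollapsed manifolds with positive Ricci curvature and unbounded Betti numbers. Nor can one expect to bound the order of the torsion, as circle bundles over $T^2$ show.

Our constants depend on those of \cite{KW}, and we have not made them explicit. In particular, we say nothing about Gromov's conjectured bound $2^n$ in nonnegative sectional curvature.

Finally, the manifolds of our second example collapse. We do not know whether the problem of Shen and Wu has a positive answer in all degrees once a lower bound on the volume is added. By Lemma \ref{lem:model}, it would suffice to show that the subspaces $\Phi_*H_k(M^+)$ then take finitely many positions.

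\begin{thebibliography}{99}
\bibitem{An} M.~T. Anderson, Short geodesics and gravitational instantons, \emph{J. Differential Geom.} 31 (1990).
\bibitem{Br} K.~S. Brown, \emph{Cohomology of Groups}, Springer, 1982.
\bibitem{BCP} T. Budzinski, N. Curien and B. Petri, On the minimal diameter of closed hyperbolic surfaces, \emph{Duke Math. J.} 170 (2021).
\bibitem{GS} D. Govc and P. Skraba, An approximate nerve theorem, \emph{Found. Comput. Math.} 18 (2018).
\bibitem{GP} R.~E. Greene and P. Petersen, Little topology, big volume, \emph{Duke Math. J.} 67 (1992).
\bibitem{Gr81} M. Gromov, Curvature, diameter and Betti numbers, \emph{Comment. Math. Helv.} 56 (1981).
\bibitem{Gr82} M. Gromov, Volume and bounded cohomology, \emph{Publ. Math. IH\'ES} 56 (1982).
\bibitem{Ho} H. Hopf, \"Uber die Topologie der Gruppen-Mannigfaltigkeiten und ihre Verallgemeinerungen, \emph{Ann. of Math.} 42 (1941).
\bibitem{HKRX} H. Huang, L. Kong, X. Rong and S. Xu, Collapsed manifolds with Ricci bounded covering geometry, arXiv:1808.03774.
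\bibitem{KW} V. Kapovitch and B. Wilking, Structure of fundamental groups of manifolds with Ricci curvature bounded below, arXiv:1105.5955.
\bibitem{LS} C. L\"oh and R. Sauer, Bounded cohomology of amenable covers via classifying spaces, \emph{Enseign. Math.} 66 (2020).
\bibitem{Ma} A.~M. Macbeath, Groups of homeomorphisms of a simply connected space, \emph{Ann. of Math.} 79 (1964).
\bibitem{Pr} G. Perelman, Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers, in \emph{Comparison Geometry}, MSRI Publ. 30, 1997.
\bibitem{Pe} P. Petersen, A finiteness theorem for metric spaces, \emph{J. Differential Geom.} 31 (1990).
\bibitem{Sa} R. Sauer, Amenable covers, volume and $L^2$-Betti numbers of aspherical manifolds, \emph{J. Reine Angew. Math.} 636 (2009).
\bibitem{SY} J.-P. Sha and D.-G. Yang, Examples of manifolds of positive Ricci curvature, \emph{J. Differential Geom.} 29 (1989).
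\bibitem{SW99} Z. Shen and J.-Y. Wu, Curvature, diameter and bounded Betti numbers, arXiv:math/9912123.
\bibitem{SW26} Z. Shen and J.-Y. Wu, Curvature, diameter and bounded Betti numbers: a revisit via the generalized Margulis lemma, arXiv:2610.18530.
\bibitem{Th} R. Thom, Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables, \emph{Comment. Math. Helv.} 28 (1954).
\bibitem{We} G. Wei, Ricci curvature and Betti numbers, \emph{J. Geom. Anal.} 7 (1997).
\end{thebibliography}

\end{document}
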